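\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{obse}[thm]{Observation}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{problem}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\GS}{\mathrm{GS}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathcal L}
\newcommand{\BB}{\mathcal B}

\title{The Golod--Shafarevich inequality is asymptotically tight in every depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By the Golod--Shafarevich inequality, a finite $p$-group with $d$ generators whose defining relations have depth at least $k$ needs at least $d^k(k-1)^{k-1}/k^k$ relations. Wisliceny showed in 1981 that this is asymptotically best possible for $k=2$. We prove that it is asymptotically best possible for every $k$, and in fact whenever $d+k\to\infty$. In particular, the least number of relations of depth $k$ that define a finite $p$-group on two generators is $\left(\frac1e+o(1)\right)\frac{2^k}{k}$.

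The same asymptotics hold for Lie algebras and for associative algebras over every field. For a large number of generators we also prove a converse of the Golod--Shafarevich theorem for relations of several different depths.

The construction adapts the process of repeated small cuts with which Gebauer, Szab\'o and Tardos showed that the Local Lemma is tight for SAT. Their process uses new clauses at every stage. A valuation argument lets a single set of relations serve all the stages.
\end{abstract}

\section{Introduction}

A finite $p$-group cannot be defined by few relations. Golod and Shafarevich \cite{GS} proved this in 1964 in order to solve the class field tower problem. In the form due to Gasch\"utz and Vinberg \cite{Vinberg}, their theorem says that a finite $p$-group with a minimal generating set of size $d$ needs more than $d^2/4$ relations.

More relations are needed if they lie deep in the free group. Let $\Phi$ be the free pro-$p$ group on $d$ generators. An element $w\in\Phi$ has {\em depth at least $k$} if $w-1$ lies in the $k$th power of the augmentation ideal of $\mathbb F_p[[\Phi]]$, that is, if $w$ belongs to the $k$th term of the Zassenhaus filtration. Examples are products of commutators of length $k$, and $q$th powers where $q\ge k$ is a power of $p$. For $d,k\ge2$ let $r_p(d,k)$ be the least number of relators of depth at least $k$ that define a finite quotient of $\Phi$. The general form of the inequality (see Koch \cite{Koch69,Koch}) gives
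\begin{equation}\label{gs}
r_p(d,k)\ge\GS(d,k):=\frac{(k-1)^{k-1}}{k^k}\,d^k>\frac{d^k}{ek}.
\end{equation}
Deep relations occur naturally. Koch and Venkov \cite{KV} showed that for odd $p$ the Galois group of the $p$-class field tower of an imaginary quadratic field has relations of depth at least $3$. They then used the case $k=3$ of the inequality to prove that the tower is infinite whenever $d\ge3$.

The sharpness of the inequality has been studied since it appeared; see the survey of Ershov \cite{Ershov}. Killing the basic commutators of length $k$ and a power of each generator gives
\begin{equation}\label{trivial}
r_p(d,k)\le\frac{d^k}k+d.
\end{equation}
The main terms of \eqref{gs} and \eqref{trivial} differ by the factor $(k/(k-1))^{k-1}$, which grows from $2$ to $e$. For $k=2$ Kostrikin \cite{Kostrikin} found examples with about $d^2/3$ relations. Wisliceny \cite{W81} then closed the gap by constructing finite $p$-groups and nilpotent Lie algebras with $d^2/4+O(d)$ relations. To our knowledge the asymptotic value of $r_p(d,k)$ has remained undetermined for every fixed $k\ge3$, and also for every fixed $d$ as $k\to\infty$.

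Our main theorem determines it in all these cases.

\begin{thm}\label{main}
As $d+k\to\infty$ we have, uniformly in the prime $p$,
$$\GS(d,k)\le r_p(d,k)=(1+o(1))\,\GS(d,k).$$
Moreover, as $k\to\infty$ we have, uniformly in $d\ge2$ and $p$,
$$r_p(d,k)=\left(\frac1e+O\left(k^{-1/7}\right)\right)\frac{d^k}k.$$
\end{thm}

A similar gap used to exist for a problem about satisfiability. The Local Lemma shows that a $k$-CNF formula is satisfiable if each variable occurs at most $2^k/(ek)$ times, while the known unsatisfiable formulas had about $2^k/k$ occurrences. Gebauer, Szab\'o and Tardos \cite{GST} showed that the lopsided version of the lemma gives the right constant. They build a tree by a long sequence of small cuts, each of which makes the next one cheaper. The constant $e$ is the threshold at which the continuous limit of this process no longer gets stuck.

We run such a process on the words in the generators. The main obstacle is that different parts of a formula can contain different clauses, whereas a relation holds at every position of every word. We overcome it by adding up the expressions needed at different stages, and then separating the summands with a valuation. For $k=2$, relations that combine monomials from disjoint ranges of generators go back to Wisliceny \cite{W81,W90}.

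\subsection{Schedules}

All our upper bounds come from one combinatorial object, which we now define.

Let $X$ be an alphabet of $d$ letters with a weight function $\wt:X\to\Z$. The weight of a word is the sum of the weights of its letters, and its {\em type} is the sequence of these weights. For words of equal length we write $u\prec v$ if the type of $u$ is lexicographically smaller than the type of $v$. This is a strict partial order, and $u\prec v$ implies $u'uu''\prec u'vu''$.

A non-empty word $b$ is {\em admissible} if there is a Lie polynomial $[b]$ with integer coefficients whose expansion in the free associative ring has the form
$$[b]=b+(\text{an integer combination of rearrangements $v$ of $b$ with $b\prec v$}).$$
We fix one such polynomial for each admissible word. Every letter is admissible, with $[x]=x$.

A {\em schedule} with $m$ stages consists of a weight function together with
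\begin{itemize}
\item[(i)] finite sets $B_1,\ldots,B_m$ of admissible words, whose union contains $X$, and
\item[(ii)] {\em degrees} $k_1,\ldots,k_m\ge2$, where $k_\alpha$ exceeds the length of every word in $B_\alpha$.
\end{itemize}
For a non-empty word $u$ let $\omega(u)$ be the least index $\omega$ such that $u$ has a factor in $B_\omega$. A {\em term} of the schedule is a triple $(\alpha,b,u)$ with
$$b\in B_\alpha,\qquad |bu|=k_\alpha,\qquad \omega(u)\ge\alpha.$$
This term is {\em born} at stage $\alpha$, and it is {\em alive} at the stages $s$ in its {\em lifetime} $[\alpha,\omega(u)]$. Its degree is $k_\alpha$ and its {\em level} is $\wt(bu)-\alpha$.

Let $M_k(c,s)$ be the number of terms of degree $k$ and level $c$ that are alive at stage $s$. The {\em width} of the schedule in degree $k$ is
$$w_k=\sum_{c\in\Z}\ \max_{1\le s\le m}M_k(c,s).$$
In our schedules this is close to the largest number of terms alive at one time. The levels are needed only to make the construction work over finite fields.

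\begin{thm}\label{connection}
Suppose there is a schedule on $d$ letters with $m$ stages, degrees at most $K$, and widths $w_2,\ldots,w_K$. Let $F$ be a field and $p$ a prime.
\begin{itemize}
\item[\rm(a)] There is a graded Lie algebra over $F$, with $d$ generators of degree one and at most $w_k$ defining relations of each degree $k$, which vanishes in all degrees $n\ge2^mK$.
\item[\rm(b)] The same holds for associative algebras.
\item[\rm(c)] There is a finite quotient of $\Phi$ defined by at most $w_k$ relators of depth at least $k$ for each $k$, together with $d$ further relators of depth at least $K$.
\end{itemize}
\end{thm}

The next theorem supplies schedules of small width.

\begin{thm}\label{schedules}
\begin{itemize}
\item[\rm(a)] For all large $k$ and all $d\ge2$ there is a schedule on $d$ letters, with all degrees equal to $k$, such that
$$w_k\le\left(\frac1e+O\left(k^{-1/7}\right)\right)\frac{d^k}k.$$
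\item[\rm(b)] Let $c_2,\ldots,c_K\ge0$ satisfy $1-t+\sum_kc_kt^k>0$ for all $t>0$. Then there is an $\eta>0$ such that for all large $d$ some schedule on $d$ letters has degrees at most $K$ and $w_k\le(1-\eta)c_kd^k$ for every $k$.
\end{itemize}
\end{thm}

\subsection{Lie algebras and associative algebras}

Let $r^{\rm Lie}_F(d,k)$ be the least number of homogeneous relations of degree $k$ that define a finite-dimensional Lie algebra on $d$ generators over $F$. Define $r^{\rm ass}_F(d,k)$ in the same way for associative algebras. Here too the quadratic case has received most of the attention: see Anick \cite{Anick}, Wisliceny \cite{W81,W90}, and Iyudu and Shkarin \cite{IS12,IS17}.

\begin{thm}\label{algebras}
Both statements of Theorem~\ref{main} hold for $r^{\rm Lie}_F(d,k)$ and for $r^{\rm ass}_F(d,k)$, uniformly in the field $F$.
\end{thm}

Monomial relations cannot achieve this. To make an associative algebra finite-dimensional they must include a cyclic shift of every word of length $k$, so there must be at least $d^k/k$ of them.

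The vanishing of a given graded component is a Zariski open condition on the relations. Over an infinite field, Theorem~\ref{algebras} therefore also determines asymptotically how many {\em generic} relations of degree $k$ make an algebra finite-dimensional.

\subsection{Relations of several depths}

For relations of different depths the Golod--Shafarevich criterion is the sign of a polynomial. When the number of generators is large, this sign is decisive except in the boundary case.

\begin{thm}\label{mixed}
Let $c_2,\ldots,c_K\ge0$, put $P(t)=1-t+\sum_kc_kt^k$, and let $d$ be sufficiently large. Consider the pro-$p$ presentations on $d$ generators whose relators consist of at most $c_kd^k$ elements of depth at least $k$ for each $2\le k\le K$.
\begin{itemize}
\item[\rm(a)] If $P(t)<0$ for some $t>0$, then all of them define infinite groups.
\item[\rm(b)] If $P(t)>0$ for all $t>0$, then one of them defines a finite group.
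\end{itemize}
The corresponding statements hold for homogeneous presentations of Lie algebras and of associative algebras over every field.
\end{thm}

Part (a) is the classical theorem, and part (b) is the new converse.

\subsection{Translation-invariant quantum satisfiability}

Let $\Pi$ be an orthogonal projection on $(\mathbb C^d)^{\otimes k}$. Call it {\em frustrated} if, for some $n$, no non-zero vector in $(\mathbb C^d)^{\otimes n}$ is annihilated by $\Pi$ on every block of $k$ consecutive factors. Movassagh et al.\ \cite{Mov} studied chains with $k=2$, where the threshold rank $d^2/4$ appears. He, Li, Sun and Zhang \cite{HLSZ} proved that Shearer's form of the quantum Local Lemma is tight when the local dimensions are large and the projections may be chosen independently. For chains we obtain asymptotic tightness with a single projection, even on qubits.

\begin{cor}\label{quantum}
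The least rank of a frustrated projection on $(\mathbb C^d)^{\otimes k}$ is $(1+o(1))\,\GS(d,k)$ as $d+k\to\infty$.
\end{cor}

\subsection{Notation}

We write $[m]=\{1,\ldots,m\}$, and $|u|$ for the length of a word $u$. A {\em factor} of a word is a block of consecutive letters. A word {\em avoids} a set $B$ if it has no factor in $B$. For a Laurent polynomial $f$, the norm $\|f\|$ is the sum of the absolute values of its coefficients; thus $\|fg\|\le\|f\|\,\|g\|$. All constants implied by $O(\cdot)$ are absolute.

\subsection{Organization of this paper}

Section~\ref{sec:apply} proves Theorem~\ref{connection} and deduces all the upper bounds from Theorem~\ref{schedules}. Section~\ref{sec:basic} introduces the words from which we build schedules for large $k$. Section~\ref{sec:informal} explains the construction informally, and Section~\ref{sec:formal} proves Theorem~\ref{schedules}. The lower bounds are recalled in Section~\ref{sec:lower}. Section~\ref{sec:outlook} contains a refinement and some open problems.

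\section{Applying Schedules}\label{sec:apply}

Fix a schedule. Let $A$ be the free associative $F$-algebra on $X$, and let $L\subset A$ be the free Lie algebra on $X$.

For each non-empty word $u$ choose a factorization $u=u'b'u''$ with $b'\in B_{\omega(u)}$, and put
$$\hat u=u'[b']u''\in A.$$
Then $\hat u$ is $u$ plus a combination of rearrangements $v\succ u$. The transition matrix is unitriangular, which gives the following.

\begin{obse}\label{basis}
For every $n\ge1$ the elements $\hat u$ with $|u|=n$ form a basis of the degree $n$ part of $A$.
\end{obse}

A {\em chain} is a set of terms of the same degree and the same level whose lifetimes are pairwise disjoint.

\begin{obse}\label{chains}
The terms of degree $k$ can be partitioned into $w_k$ chains.
\end{obse}
\begin{proof}
Process the terms of degree $k$ and level $c$ in order of birth. Put each term into an existing chain if possible, and otherwise open a new chain. When a chain is opened, every existing chain has a term alive at that stage. Hence exactly $\max_sM_k(c,s)$ chains are opened.
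\end{proof}

We fix such a partition for each $k$. Every chain will give one relation.

\subsection{Lie algebras}

\begin{proof}[Proof of Theorem~\ref{connection}(a)]
The rule $y\cdot x=[y,x]$ for $x\in X$ makes $L$ a right $A$-module. By the Jacobi identity, $y\cdot z=[y,z]$ for all $z\in L$. For each chain $C$ in the partition put
\begin{equation}\label{relation}
\rho_C=\sum_{(\alpha,b,u)\in C}[b]\cdot\hat u .
\end{equation}
This is a homogeneous Lie polynomial with integer coefficients. Let $\Lambda$ be the quotient of $L$ by the ideal generated by all the $\rho_C$. We must show that $\Lambda_n=0$ for $n\ge2^mK$.

Let $\tau$ be an indeterminate of degree zero. Define a homomorphism of Lie algebras
$$\phi:L\to\Lambda\otimes_FF[\tau,\tau^{-1}],\qquad \phi(x)=\tau^{-\wt(x)}x\quad(x\in X).$$
Every word in the expansion of $[b]\cdot\hat u$ has weight $\wt(bu)$, and $\wt(bu)-\alpha$ is constant on a chain. Since $\rho_C\cdot v$ vanishes in $\Lambda$, we get
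\begin{equation}\label{twisted}
\sum_{(\alpha,b,u)\in C}\tau^\alpha\,\phi([b]\cdot\hat uv)=0
\qquad\text{for every $C$ and every word $v$.}
\end{equation}

Let $\LL$ be the $F[\tau]$-span of $\phi(L)$. It is a graded Lie algebra over $F[\tau]$. Each component $\LL_n$ is finitely generated and torsion-free, and hence is a free $F[\tau]$-module. Let $J_\alpha$ be the $F[\tau]$-span of the elements $\phi([b]\cdot v)$, where $b\in B_\alpha$ and $v$ is any word, possibly empty. Each $J_\alpha$ is a graded ideal of $\LL$. Every letter lies in some $B_\alpha$, so
\begin{equation}\label{sum}
\LL=J_1+\cdots+J_m.
\end{equation}

Put $D_s=2^{s-1}K$. We prove by induction on $s=1,\ldots,m+1$ that
\begin{equation}\label{claim}
J_\alpha\subseteq\tau^{s-\alpha}\LL
\quad\text{in all degrees $n\ge D_s$, for all $\alpha\le\min(s,m)$.}
\end{equation}
The case $\alpha=s$ is trivial, and in particular \eqref{claim} holds for $s=1$. Assume that it holds for some $s\le m$, and fix a degree $n\ge2D_s$.

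\medskip\noindent{\em Step 1: if $\alpha\le s$ and $\omega<s$, then $[J_\alpha,J_\omega]\subseteq\tau^{s+1-\alpha}\LL$ in degree $n$.}

Take homogeneous $y\in J_\alpha$ and $z\in J_\omega$ whose degrees sum to $n$. One of them has degree at least $D_s$.

Suppose first that $z$ does. Since $\omega<s$, \eqref{claim} gives $z=\tau z'$ with $z'\in\LL$ homogeneous. The element $[y,z']$ lies in the ideal $J_\alpha$ and has degree $n$, so it lies in $\tau^{s-\alpha}\LL$. Thus $[y,z]\in\tau^{s+1-\alpha}\LL$.

Suppose instead that $y$ has degree at least $D_s$. Then $y=\tau^{s-\alpha}y'$ with $y'\in\LL$ homogeneous. The element $[y',z]$ lies in the ideal $J_\omega$ and has degree $n$, so it lies in $\tau\LL$. Again $[y,z]\in\tau^{s+1-\alpha}\LL$.

\medskip\noindent{\em Step 2: if $\alpha\le s$, $b\in B_\alpha$, $|bu|=k_\alpha$ and $|buv|=n$, then}
\begin{equation}\label{goal}
\tau^\alpha\phi([b]\cdot\hat uv)\in\tau^{s+1}\LL.
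\end{equation}

Suppose first that $\omega(u)<s$. With $\hat u=u'[b']u''$ we have
$$[b]\cdot\hat uv=\big[\,[b]\cdot u',\,[b']\,\big]\cdot u''v.$$
The image of this element under $\phi$ lies in the ideal $[J_\alpha,J_{\omega(u)}]$, so \eqref{goal} follows from Step 1.

Now suppose that $\omega(u)\ge s$. Then $(\alpha,b,u)$ is a term alive at stage $s$. Apply \eqref{twisted} to its chain, and let $(\alpha^*,b^*,u^*)$ be any other term of that chain. Its lifetime does not contain $s$. If $\alpha^*>s$, then its summand lies in $\tau^{s+1}\LL$ because of the coefficient $\tau^{\alpha^*}$. Otherwise $\alpha^*\le\omega(u^*)<s$, and its summand lies in $\tau^{s+1}\LL$ by the previous paragraph. So the one remaining summand lies there too, which is \eqref{goal}.

\medskip
Since $n\ge k_\alpha$, Observation~\ref{basis} shows that the elements $\phi([b]\cdot\hat uv)$ of Step 2 span $J_\alpha$ in degree $n$. Dividing \eqref{goal} by $\tau^\alpha$ proves \eqref{claim} for $s+1$.

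Finally take $s=m+1$. By \eqref{sum} and \eqref{claim} we have $\LL_n=\tau\LL_n$ for $n\ge2^mK$. A free $F[\tau]$-module with this property is zero. But $\phi$ maps each Lie monomial to a power of $\tau$ times its image in $\Lambda$, so $\Lambda_n=0$.
\end{proof}

\subsection{Associative algebras}

\begin{proof}[Proof of Theorem~\ref{connection}(b)]
Repeat the proof above with $L$ replaced by the span of the non-empty words in $A$, and with $y\cdot v$ denoting the ordinary product. Now $J_\alpha$ is a right ideal of $\LL$. Equations \eqref{twisted} and \eqref{sum} remain valid. Brackets were used only to prove \eqref{goal} in the case $\omega(u)<s$, so it is enough to redo that case.

Write $\phi([b]\hat uv)=yz$, where
$$y=\phi([b]u')\in J_\alpha,\qquad z=\phi([b']u''v)\in J_{\omega(u)}.$$
The degree of $z$ is at least $n-K\ge D_s$, so $z=\tau z'$ with $z'\in\LL$ homogeneous. Then $yz'$ lies in $J_\alpha$ and has degree $n$. Hence $yz'\in\tau^{s-\alpha}\LL$, and \eqref{goal} follows.
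\end{proof}

\subsection{Groups}

\begin{proof}[Proof of Theorem~\ref{connection}(c)]
Regard $X$ as a free generating set of $\Phi$. If the chain $C$ has degree $k$, then the Lie polynomial $\rho_C$ of \eqref{relation} is an integer combination of iterated brackets of $k$ letters. Let $r_C\in\Phi$ be the corresponding product of powers of iterated commutators, taken in any order. It has depth at least $k$. Let $q\ge K$ be a power of $p$, and let $G$ be the pro-$p$ group defined by the relators $r_C$ and $x^q$, $x\in X$.

Let $G_1\ge G_2\ge\cdots$ be the closed lower central series of $G$. Commutation makes $\mathfrak g=\bigoplus_nG_n/G_{n+1}$ a graded Lie algebra over $\Z_p$, generated by the images of the letters. These images are killed by $q$. Hence $q\mathfrak g=0$, and every component $\mathfrak g_n$ is finite.

The polynomials $\rho_C$ vanish in $\mathfrak g$, so $\mathfrak g/p\mathfrak g$ is a quotient of the Lie algebra $\Lambda$ of part (a) over $\mathbb F_p$. For $n\ge2^mK$ we get $\mathfrak g_n=p\mathfrak g_n$, and therefore $\mathfrak g_n=0$. The subgroups $G_n$ of a pro-$p$ group have trivial intersection, so $G_n=1$ for these $n$. Thus $G$ is finite.
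\end{proof}

\subsection{The upper bounds}

We now assume Theorem~\ref{schedules}.

\begin{proof}[Proof of Theorem~\ref{mixed}(b)]
Apply Theorem~\ref{connection} to the schedule of Theorem~\ref{schedules}(b). This settles the case of algebras. Since $P$ is positive, some $c_k$ is positive. For groups we count the $d$ additional relators among those of depth at least $k$, which is possible once $\eta c_kd^k\ge d$.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorems~\ref{main} and \ref{algebras}]
We have $d\le2^{1-k}d^k$. Hence Theorems~\ref{connection} and \ref{schedules}(a) give the upper bound $(1/e+O(k^{-1/7}))d^k/k$ in all three settings. Given $\epsilon>0$, this is at most $(1+\epsilon)\GS(d,k)$ for all $d$ once $k\ge k_0(\epsilon)$.

For each of the finitely many $k<k_0$ we use
$$\max_{t>0}\frac{t-1}{t^k}=\frac{(k-1)^{k-1}}{k^k}.$$
This shows that Theorem~\ref{mixed}(b) applies with $c_k=(1+\epsilon)(k-1)^{k-1}/k^k$ and all other coefficients zero. So the bound $(1+\epsilon)\GS(d,k)$ holds outside a finite set of pairs $(d,k)$. The schedules do not depend on $p$ or $F$, and neither does this set.
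\end{proof}

\begin{proof}[Proof of Corollary~\ref{quantum}]
Identify $(\mathbb C^d)^{\otimes n}$ with the degree $n$ part of the free associative algebra. The vectors annihilated by $\Pi$ on every block form the orthogonal complement of the degree $n$ part of the ideal generated by the range of $\Pi$. So $\Pi$ is frustrated exactly when the quotient by this ideal is finite-dimensional. The least possible rank is therefore $r^{\rm ass}_{\mathbb C}(d,k)$, and Theorem~\ref{algebras} applies.
\end{proof}

\section{Markers and Basic Statements}\label{sec:basic}

When $d$ is large compared with $k$, the sets $B_\alpha$ can consist of letters. For small alphabets we need longer admissible words.

\subsection{Markers}

Give weight $0$ to $\lfloor d/2\rfloor$ of the letters and weight $1$ to the others. Put $\theta=\lfloor d/2\rfloor/d$, so that $1/3\le\theta\le1/2$ and $\theta\ge1/d$. Fix an integer $h\ge1$ and let $\ell=2h+1$. A {\em marker} is a word of length $\ell$ whose type has the form
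$$\underbrace{0\cdots0}_{h}\ 1\ \underbrace{*\cdots*}_{h-1}\ 1,$$
where each $*$ is arbitrary. The set $\BB$ of markers has $\theta^h(1-\theta)^2d^\ell$ elements. It is a variant of Gilbert's synchronizing codes \cite{Gilbert}, and the bracketing below is the familiar one from Lazard elimination.

\begin{lemma}\label{markers}
Distinct occurrences of markers in a word do not overlap. Every marker is admissible.
\end{lemma}
\begin{proof}
An overlap would make a non-empty proper suffix of a marker equal to a prefix of a marker. The suffix ends with weight $1$, so its length would exceed $h$, and its type would begin with $h$ zeros. This is impossible, because the type of a marker has $h$ consecutive zeros only at its start.

Next, cut a marker $b$ after every letter of weight $1$. This gives $b=y_0y_1\cdots y_j$, where $y_0$ has type $0^h1$ and each other piece has type $0^i1$ with $i<h$. For a piece $y=z_1\cdots z_iz$ put
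$$\langle y\rangle=[z_1,[z_2,\ldots,[z_i,z]\ldots]].$$
Its expansion is $y$ plus signed rearrangements in which $z$ is not last. All these rearrangements are $\succ y$. Now put
$$[b]=[\ldots[[\langle y_0\rangle,\langle y_1\rangle],\langle y_2\rangle],\ldots,\langle y_j\rangle].$$
Expanding the outer brackets gives $\langle y_0\rangle\cdots\langle y_j\rangle$, plus signed products that begin with a piece other than the first. The first product is $b$ plus a combination of words $\succ b$. Every word in the other products has a letter of weight $1$ among its first $h$ letters, and so is $\succ b$ as well.
\end{proof}

\subsection{Words avoiding a set of markers}

Let $g(z)=\theta+(1-\theta)z$. Then $g^n$ is the generating function of the weight of a uniformly random word of length $n$. Small shifts hardly change this distribution.

\begin{obse}\label{shift}
Let $f$ be a Laurent polynomial with non-negative coefficients, with $f(1)=1$ and with all exponents in $[-y,y]$. For $n\ge1$ and $0\le i\le n$ we have
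$$\|fg^{n-i}-g^n\|=O\left((y+i)/\sqrt n\right).$$
\end{obse}
\begin{proof}
The left side is at most $2$, so we may assume $i\le n/2$. The coefficients of $g^{n-i}$ are unimodal and are all $O(1/\sqrt n)$. Hence $\|(z-1)g^{n-i}\|=O(1/\sqrt n)$, and telescoping gives $\|(z^j-1)g^{n-i}\|=O(|j|/\sqrt n)$ for every integer $j$. By averaging over $j$ we get
$$\|(f-1)g^{n-i}\|=O(y/\sqrt n),\qquad \|(g^i-1)g^{n-i}\|=O(i/\sqrt n).$$
The triangle inequality finishes the proof.
\end{proof}

\begin{lemma}\label{avoid}
Let $B\subseteq\BB$, $\beta=|B|/d^\ell$ and $n\ge\ell$. Put $U(z)=d^{-n}\sum_uz^{\wt(u)}$, where $u$ runs over the words of length $n$ that avoid $B$. Then
\begin{itemize}
\item[\rm(a)] $U(1)\le e^{-\beta(n-\ell)}$, and
\item[\rm(b)] $\|U-U(1)g^n\|=O\left(n\beta\,e^{n\beta}\,\ell/\sqrt n\right)$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Let $\pi_i$ be the probability that a random word of length $i$ avoids $B$. Markers do not overlap. So for $i\ge\ell$, the first occurrence of a word of $B$ ends at position $i$ with probability exactly $\beta\pi_{i-\ell}$. Therefore
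$$\pi_i=\pi_{i-1}-\beta\pi_{i-\ell}\le(1-\beta)\pi_{i-1},$$
and (a) follows.

(b) We may assume $\beta>0$. Let $H(z)=d^{-\ell}\sum_{b\in B}z^{\wt(b)}$. There are $\binom{n-j(\ell-1)}j$ ways to place $j$ disjoint blocks of length $\ell$ in a word of length $n$. Inclusion--exclusion over the occurrences of words of $B$ gives
$$U=\sum_{0\le j\le n/\ell}(-1)^j\binom{n-j(\ell-1)}jH^jg^{n-j\ell}.$$
Replacing each $H^jg^{n-j\ell}$ by $\beta^jg^n$ turns the right side into $U(1)g^n$. By Observation~\ref{shift}, applied to $f=(H/\beta)^j$,
$$\|H^jg^{n-j\ell}-\beta^jg^n\|=O\left(\beta^jj\ell/\sqrt n\right).$$
The binomial coefficient is at most $n^j/j!$, and $\sum_jj(n\beta)^j/j!=n\beta e^{n\beta}$.
\end{proof}

\section{Informal Continuous Construction}\label{sec:informal}

This section is heuristic and is not used in the proofs. It explains the constant $1/e$ and the relation to \cite{GST}.

Think of words as paths in the $d$-ary tree, and of each stage as cutting off the paths that contain certain markers. Suppose the markers removed so far have total density $a/k$. A random word of length $k$ contains about $a$ of them on average, and avoids them with probability about $e^{-a}$. At the next stage we raise the density to $a'/k$. The terms alive at that stage consist of an old or new marker, followed by a word avoiding the old markers. Their number is about
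$$a'e^{-a}\,\frac{d^k}k.$$
A budget of $d^k/(Tk)$ living terms therefore allows us to go from $a$ to $a'=e^a/T$. In the variable $y=Ta$ this is the iteration
$$y\mapsto e^{y/T}.$$
The same iteration governs the repeated cuts in \cite[Section 4]{GST}. It has a fixed point when $T\ge e$, and it escapes to infinity when $T<e$.

If every term were a separate relation, very small steps would cost a total of
$$\frac{d^k}k\int_0^\infty e^{-a}\,da=\frac{d^k}k,$$
which is no better than \eqref{trivial}. Theorem~\ref{connection} lets us reuse a relation once its current term has died. We then pay only for the most expensive moment, namely
$$\frac{d^k}k\,\max_{a\ge0}ae^{-a}=\frac{d^k}{ek}.$$

For fixed $k$ and large $d$ we remove letters instead of markers. When a proportion $\lambda$ of the letters remains, about $(1-\lambda)\lambda^{k-1}d^k$ terms are alive. The maximum over $\lambda$ is exactly $\GS(d,k)$.

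In both cases we still have to check that splitting the terms into levels costs little.

\section{Formal Construction of Schedules}\label{sec:formal}

\subsection{Large degree}

\begin{proof}[Proof of Theorem~\ref{schedules}(a)]
We use the weights and markers of Section~\ref{sec:basic}, where $h$ is the least integer with $\theta^h\le k^{-2/3}$. Then
$$\ell=O(\ln k),\qquad d^\ell\ge\theta^{-2h}\ge k^{4/3},\qquad |\BB|\ge\tfrac1{12}k^{-2/3}d^\ell.$$
Put
$$\sigma=\left\lfloor k^{-8/7}d^\ell\right\rfloor,\qquad \delta=\frac{\sigma k}{d^\ell},\qquad
m=\left\lceil\frac{3\ln k}\delta\right\rceil+1,\qquad m_0=\left\lceil\frac{\ln k}{7\delta}\right\rceil.$$
Then $\frac12k^{-1/7}\le\delta\le k^{-1/7}$ and $m_0<m$. For large $k$ we have
$$(m-1)\sigma\le\frac{4\ln k}k\,d^\ell\le|\BB|.$$
So we can choose pairwise disjoint sets $B_1,\ldots,B_{m-1}\subseteq\BB$, each of size $\sigma$. Let $B_m=X$, and let all degrees be $k$. By Lemma~\ref{markers} this is a schedule.

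Write $M(c,s)=M_k(c,s)$ and $\kappa=1-2\ell/k$. For $s\le m$ the set $B_1\cup\cdots\cup B_{s-1}$ has density $\beta=(s-1)\delta/k$. By Lemma~\ref{avoid}(a), a random word of any length $n\ge k-\ell$ avoids this set with probability at most
\begin{equation}\label{clean}
e^{-\kappa(s-1)\delta}.
\end{equation}

Let $N$ be the number of terms born after stage $m_0$. Any other term that is alive after stage $m_0$ is also alive at stage $m_0$. Hence
\begin{equation}\label{split}
w_k\le N+\sum_c\max_{s\le m_0}M(c,s).
\end{equation}

\paragraph{The late stages.}
By \eqref{clean}, at most $\delta e^{-\kappa(\alpha-1)\delta}d^k/k$ terms are born at a stage $\alpha<m$. At most $d^kk^{-3\kappa}\le d^k/k^2$ terms are born at stage $m$. Summing the geometric series gives
\begin{equation}\label{late}
N\le\left(\frac{\delta\,e^{-\kappa m_0\delta}}{1-e^{-\kappa\delta}}+\frac1k\right)\frac{d^k}k=O\left(k^{-1/7}\right)\frac{d^k}k.
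\end{equation}
Here we used $e^{-\kappa m_0\delta}\le k^{-\kappa/7}=O(k^{-1/7})$.

\paragraph{The early stages.}
Let $s\le m_0$ and $n=k-\ell$. A term alive at stage $s$ consists of any $b\in B_\alpha$ with $\alpha\le s$, together with any word $u$ of length $n$ that avoids $B_1\cup\cdots\cup B_{s-1}$. Let $U_s$ be the polynomial of Lemma~\ref{avoid} for these words $u$, and put
$$E_s(z)=d^{-\ell}\sum_{\alpha\le s}\ \sum_{b\in B_\alpha}z^{\wt(b)-\alpha}.$$
Then $E_s(1)=s\delta/k$ and
$$Q_s(z):=\sum_cM(c,s)z^c=d^kE_s(z)U_s(z).$$
By \eqref{clean} and the inequality $xe^{-\kappa x}\le1/(\kappa e)$, the number of terms alive at stage $s$ is
\begin{equation}\label{peak}
Q_s(1)\le s\delta\,e^{-\kappa(s-1)\delta}\,\frac{d^k}k\le\frac{e^\delta}{\kappa e}\cdot\frac{d^k}k=\left(\frac1e+O\left(k^{-1/7}\right)\right)\frac{d^k}k.
\end{equation}

Next we show that their levels have almost the same distribution at all early stages. We have
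$$Q_s-Q_s(1)g^n=d^kE_s\big(U_s-U_s(1)g^n\big)+d^kU_s(1)\big(E_s-E_s(1)\big)g^n.$$
To the first summand we apply Lemma~\ref{avoid}(b), with $n\beta\le s\delta\le\frac17\ln k+1$. To the second we apply Observation~\ref{shift}, with $f=E_s/E_s(1)$, $i=0$ and $y=m_0+\ell$. Since $m_0=O(k^{1/7}\ln k)$, we obtain
\begin{equation}\label{levels}
\|Q_s-Q_s(1)g^n\|=\frac{d^k}k\,s\delta\cdot O\left(\frac{\ell\,k^{1/7}\ln k+m_0+\ell}{\sqrt k}\right)
=O\left(k^{-5/14}\ln^3k\right)\frac{d^k}k.
\end{equation}

The coefficients of $g^n$ are non-negative and sum to $1$. Therefore
$$\sum_c\max_{s\le m_0}M(c,s)\le\max_{s\le m_0}Q_s(1)+\sum_{s\le m_0}\|Q_s-Q_s(1)g^n\|.$$
By \eqref{levels} the last sum is $O(k^{-3/14}\ln^4k)\,d^k/k$, which is $O(k^{-1/7})\,d^k/k$. Together with \eqref{split}, \eqref{late} and \eqref{peak}, this proves the required bound on $w_k$.
\end{proof}

\subsection{Large alphabet}

\begin{proof}[Proof of Theorem~\ref{schedules}(b)]
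Put $R(\lambda)=\sum_kc_k\lambda^{1-k}$. The hypothesis with $t=1/\lambda$ says that $R(\lambda)>1-\lambda$ on $(0,1]$. The function $R$ is continuous there and tends to infinity as $\lambda\to0$. So there is an $\eta\in(0,1/2)$ such that
\begin{equation}\label{margin}
(1-2\eta)R(\lambda)\ge1-\lambda+\eta\qquad(0<\lambda\le1).
\end{equation}
Fix an integer $m\ge K/\eta$. For $s\in[m]$ and $2\le k\le K$ put
$$\lambda_s=\frac{m-s+1}m,\qquad n_k(s)=\left\lfloor(1-2\eta)\,m\,c_k\lambda_s^{1-k}\right\rfloor.$$
Each $n_k(s)$ is non-decreasing in $s$, and \eqref{margin} gives
$$\sum_kn_k(s)\ge(s-1)+m\eta-(K-1)\ge s.$$
We can therefore choose the degrees $k_1,\ldots,k_m$ one at a time so that
$$|\{\alpha\le s:k_\alpha=k\}|\le n_k(s)\qquad\text{for all $s$ and $k$.}$$

Let $W=\lceil d/m\rceil$, and let $X$ be any $d$-element subset of $[m]\times[W]$. Give the letter $(\alpha,j)$ weight $j$, and let $B_\alpha$ be the set of letters with first coordinate $\alpha$. This defines a schedule.

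We count the terms $(\alpha,b,u)$ of degree $k$ and level $c$ that are alive at stage $s$. There are at most $n_k(s)$ choices for $\alpha$. The first coordinates of the letters of $u$ are all at least $s$, which leaves $(m\lambda_s)^{k-1}$ choices for them. The weights $j_1,\ldots,j_{k-1}$ of these letters then determine $b$, because
$$\wt(b)=c+\alpha-(j_1+\cdots+j_{k-1}).$$
As $\wt(b)\in[W]$, they must satisfy $-m<c-(j_1+\cdots+j_{k-1})\le W$. Let $S_k(c)$ be the number of tuples in $[W]^{k-1}$ with this property. We have shown that
$$M_k(c,s)\le n_k(s)(m\lambda_s)^{k-1}S_k(c)\le(1-2\eta)\,c_km^kS_k(c).$$
The right side does not depend on $s$, and $\sum_cS_k(c)=(W+m)W^{k-1}$. Since $m$ is fixed,
$$w_k\le(1-2\eta)\,c_km^k(W+m)W^{k-1}\le(1-\eta)\,c_kd^k$$
for all large $d$.
\end{proof}

\section{Proof of the Lower Bounds}\label{sec:lower}

The lower bounds are classical. We use the following form of the Golod--Shafarevich theorem.

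\begin{thm}[\cite{GS,Vinberg,Koch69}; see also \cite{Ershov,Koch}]\label{classical}
Let $Z(t)=1-dt+\sum_{k=2}^Kr_kt^k$.
\begin{itemize}
\item[\rm(a)] Suppose a graded associative algebra has $d$ generators of degree one and $r_k$ defining relations of each degree $k$. Then its Hilbert series $\mathcal H(t)$ satisfies $Z(t)\mathcal H(t)\ge1$ coefficientwise.
\item[\rm(b)] Suppose a finite quotient of $\Phi$ is defined by relators that consist of $r_k$ elements of depth at least $k$ for each $k$. Then $Z(t)>0$ for $0<t<1$.
\end{itemize}
\end{thm}

The Hilbert series of a finite-dimensional associative algebra converges on $(0,1)$. By the Poincar\'e--Birkhoff--Witt theorem, so does that of the enveloping algebra of a finite-dimensional graded Lie algebra. This enveloping algebra has the same presentation as the Lie algebra. So in all three settings, finiteness implies $Z(t)>0$ on $(0,1)$.

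Suppose there are $r$ relations, all of degree $k$ or of depth at least $k$. Taking $t=\frac{k}{(k-1)d}\le1$ gives $rt^k\ge\frac1{k-1}$, that is, $r\ge\GS(d,k)$. This completes the proofs of Theorems~\ref{main} and \ref{algebras}.

For Theorem~\ref{mixed}(a), suppose $P(t_0)<0$ and $d>t_0$. Then $Z(t_0/d)\le P(t_0)<0$, so the group is infinite and the algebras are infinite-dimensional.

\section{More About Exact Values and Presentations}\label{sec:outlook}

\subsection{Infinite fields}

Over an infinite field the levels can be dispensed with. The cost above the lower bound is then at most that of one additional generator.

\begin{prop}\label{infinite}
If $F$ is infinite, then $r^{\rm Lie}_F(d,k)$ and $r^{\rm ass}_F(d,k)$ lie between $\GS(d,k)$ and $\GS(d+1,k)$ for all $d,k\ge2$.
\end{prop}
\begin{proof}
Take $m=d$, let $B_\alpha$ consist of the $\alpha$th letter, and let all degrees be $k$. The number of terms alive at stage $s$ is $s(d+1-s)^{k-1}\le\GS(d+1,k)$. As in Observation~\ref{chains}, but ignoring levels, partition the terms into at most $\GS(d+1,k)$ sets $C$ with pairwise disjoint lifetimes.

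Over the field $F(\tau)$ impose the relations $\sum_{(\alpha,b,u)\in C}\tau^\alpha[b]\cdot\hat u$. If $\phi$ is the natural map to the quotient, then \eqref{twisted} holds by definition. The proof of Theorem~\ref{connection} shows that the quotient vanishes in degree $2^dk$. This vanishing is witnessed by a non-zero minor of a matrix over $F[\tau]$. Substitute for $\tau$ an element of $F$ that is not a root of this minor.
\end{proof}

\subsection{Open problems}

We have not optimized the exponent $1/7$, and our results do not give exact values. Anick \cite{Anick} asked whether generic quadratic algebras attain the Golod--Shafarevich bound exactly. In higher degree one can ask the following.

\begin{problem}
For an infinite field $F$, is $r^{\rm ass}_F(d,k)$ always the least integer greater than $\GS(d,k)$?
\end{problem}

As in the Golod--Shafarevich theorem itself, our presentations of groups are pro-$p$ presentations. The relators are ordinary words in the generators, but we do not know whether the abstract groups they define are finite.

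\begin{problem}
Can a finite $p$-group on $d$ generators be defined, as an abstract group, by $(1+o(1))\,\GS(d,k)$ relators of depth at least $k$?
\end{problem}

\end{document}
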